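\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Rigid rotations as distorted\\ real-analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

\noindent{\bf Abstract:} We prove that every irrational rotation of the circle is distorted, and arbitrarily strongly so, in the group of real-analytic diffeomorphisms. The best regularity previously known was $C^{\infty}$, by a theorem of Artur Avila. We prove the same for the rotations of all spheres of dimension at least $3$. As bump functions are unavailable, we paste infinitely many maps along different frequencies instead of disjoint supports, and we recover them one at a time.

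\vspace{0.2cm}

\noindent{\bf Keywords:} Real-analytic diffeomorphism, rotation, distorted element, finitely generated group.

\vspace{0.2cm}

\noindent{\bf 2020 Mathematics Subject Classification:} 20F65, 37C85, 37E10, 57S05.

\section*{Introduction}

Let us first fix some vocabulary, which goes back to Gromov \cite{Gr}. If $S$ is a finite subset of a group $G$ and $f \in \langle S \rangle$, we write $\|f\|_S$ for the least number of factors from $S \cup S^{-1}$ whose product is $f$. One calls $f$ {\em distorted} in $G$ if, for some such $S$,
$$\lim_{n \to \infty} \frac{\|f^n\|_S}{n} = 0.$$
(The limit always exists, by subadditivity.)

An irrational rotation is not distorted in $\mathrm{GL}(2,\C)$; see \cite[\S 2]{CF}. John Franks and Michael Handel asked whether irrational rotations of the circle, of the $2$-torus and of the $2$-sphere become distorted among diffeomorphisms \cite[Question 1.14]{FH}. The question gets harder as the regularity increases. For the circle, Danny Calegari and Michael Freedman answered it affirmatively in class $C^1$ \cite{CF}, and Artur Avila in class $C^{\infty}$ \cite{Av} (see also \cite{BS}). The $C^{\infty}$ case was settled for $S^2$ in \cite{CF}, and for all compact manifolds by Emmanuel Militon \cite{Mi}. Recent work on smooth distortion in dimension one can be found in \cite{EM,EN}. The constructions of \cite{Av,CF,Mi} depend on diffeomorphisms with small support and, to our knowledge, the real-analytic case has remained open, even for the circle.

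This Note settles that case for the circle, for tori, and for spheres of dimension at least $3$. We denote by $\Diff^{\omega}_0(M)$ the group of real-analytic diffeomorphisms of $M$ that are isotopic to the identity.

\vspace{0.4cm}

\noindent{\bf Theorem.} {\em Let $d = 1$ or $d \geq 3$. Every rotation $g \in \SO(d+1)$ is distorted in $\Diff^{\omega}_0(S^d)$. Moreover, for each function $\phi : \mathbb{N} \to (0,\infty)$ tending to infinity, there is a finite set $S \subset \Diff^{\omega}_0(S^d)$ containing $g$ such that}
$$\liminf_{n \to \infty} \frac{\|g^n\|_S}{\phi(n)} = 0.$$

\vspace{0.2cm}

In the next statement, and throughout, $\SL(d+1,\R)$ acts on $S^d$ by $x \mapsto gx/|gx|$.

\vspace{0.4cm}

\noindent{\bf Corollary.} {\em
{\rm (i)} Every real-analytic circle diffeomorphism with Diophantine rotation number is distorted in $\Diff^{\omega}_0(S^1)$. Every translation of a torus $\mathbb{T}^d$ is distorted in $\Diff^{\omega}_0(\mathbb{T}^d)$.

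\noindent{\rm (ii)} For $d \neq 2$, an element of $\SL(d+1,\R)$ is distorted in $\Diff^{\omega}_0(S^d)$ if and only if all its eigenvalues have modulus $1$.

\noindent{\rm (iii)} For $d \neq 2$, every countable subgroup of $\SL(d+1,\R)$ lies in a finitely generated subgroup of $\Diff^{\omega}_0(S^d)$. In particular, some finitely generated group of real-analytic circle diffeomorphisms contains all rational rotations.}

\vspace{0.4cm}

We start from the mechanism by which Leonardo Dinamarca and Maximiliano Escayola \cite{DE}, building on work of Andr\'es Navas \cite{Na}, raise the regularity of a distorted element (compare \cite{Av,CF}). Infinitely many maps are pasted into one generator, which is regular provided they tend to the identity fast enough. Commutators isolate the pieces, and the affine relation then turns them into the desired elements. In class $C^{\omega}$ the pieces cannot have disjoint supports. We ask instead that they commute with rational rotations of higher and higher order, as in the method of Anosov and Katok \cite{AK}. These rotations separate the pieces, but there are infinitely many of them, so they cannot all be generators. The main new point is that each piece can be made to encode the rotation that is needed to extract the next one.

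Two limitations should be stressed. We do not settle the case of $S^2$; see Remark \ref{rem-S2}. Also, the proofs of Avila and Militon rest on the fact that {\em every} sequence of smooth diffeomorphisms tending fast enough to the identity lies in a finitely generated group. We prove in the Appendix that this is false in class $C^{\omega}$.

\section{On the encoding of sequences of linear maps}

Everything will follow from the next statement. It is essential that the bounds $L_k$ are fixed before the sequence $(g_k)$ is chosen.

\begin{prop}\label{prop-main}
{\em Let $d = 1$ or $d \geq 3$. There exist neighborhoods $V_k$ of the identity in $\SL(d+1,\R)$ and integers $L_k$, $k \geq 0$, with the following property. For every sequence $g_k \in V_k$, there is a finite set $S \subset \Diff^{\omega}_0(S^d)$ such that $g_k \in \langle S \rangle$ and $\|g_k\|_S \leq L_k$ for all $k$.}
\end{prop}

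\noindent{\bf Proof of the Theorem.} Since $\SO(d+1)$ is compact, $g^n \in V_k$ for arbitrarily large $n$. Choose an increasing sequence $(n_k)$ with $g^{n_k} \in V_k$ and $\phi(n_k) \geq kL_k$. Apply Proposition \ref{prop-main} to $g_k := g^{n_k}$, and add $g$ to the resulting set $S$. Then $\|g^{n_k}\|_S / \phi(n_k) \leq 1/k$ for $k \geq 1$. The choice $\phi(n) = n$ shows that $g$ is distorted. $\hfill\square$

\vspace{0.3cm}

\noindent{\bf Proof of the Corollary.} Distortion is invariant under conjugacy, and a product of commuting distorted elements is distorted. The latter fact gives (i) for tori. The rest of (i) follows from the theorem of Herman and Yoccoz \cite{He,Yo}: a real-analytic circle diffeomorphism with Diophantine rotation number is real-analytically conjugate to a rotation.

For (ii), suppose that all eigenvalues of $g$ have modulus $1$. Its semisimple part is conjugate to a rotation, and its unipotent part is conjugate to its own square. Both are distorted and they commute, so $g$ is distorted. Conversely, the Lipschitz constant of $g^n$ on $S^d$ is at least the ratio of its extreme singular values. If some eigenvalue has modulus different from $1$, this grows exponentially. As Lipschitz constants are submultiplicative, $g$ is then undistorted.

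For (iii), the elementary matrices with off-diagonal entry $1$ or $\sqrt{2}$ generate a dense subgroup of $\SL(d+1,\R)$. Given any sequence $(g_k)$, choose $\lambda_k$ in this subgroup with $\lambda_k g_k \in V_k$, and apply Proposition \ref{prop-main} to $(\lambda_k g_k)$. $\hfill\square$

\vspace{0.3cm}

The following standard remark reduces Proposition \ref{prop-main} to the encoding of times of a single flow.

\begin{lem}\label{lem-Lie}
{\em Let $(\zeta^t)$ be a nontrivial one-parameter subgroup of $\SL(d+1,\R)$, and let $\nu := (d+1)^2-1$. There exist $\gamma_1,\ldots,\gamma_{\nu} \in \SL(d+1,\R)$ such that, for every $\delta > 0$, the set
$$V(\delta) := \big\{ (\gamma_1 \zeta^{t_1} \gamma_1^{-1}) \cdots (\gamma_{\nu} \zeta^{t_{\nu}} \gamma_{\nu}^{-1}) : \ |t_i| < \delta \big\}$$
is a neighborhood of the identity.}
\end{lem}

\noindent{\bf Proof.} The conjugates of the infinitesimal generator span a nonzero ideal of a simple Lie algebra. Hence $\nu$ of them form a basis, and the inverse function theorem applies. $\hfill\square$

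\section{Distortion in class $C^{\omega}$ on the circle}

We write the circle as $\R/\Z$, and we set $R_{\theta}(x) := x + \theta$ and $r_k := R_{2^{-k}}$. The group $G := \PSL(2,\R)$ acts on $\R/\Z$ once $x$ is identified with the line spanned by $(\cos \pi x, \sin \pi x)$. It contains the rotations. We will use the elements
$$\sigma := R_{1/2} = \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}, \qquad U(t) := \begin{pmatrix} 1 & t \\ 0 & 1 \end{pmatrix},$$
and the identity
\begin{equation}\label{eq-three}
U(a) \, \sigma U(-b) \sigma^{-1} \, U(a) = \begin{pmatrix} 1+ab & a(2+ab) \\ b & 1+ab \end{pmatrix}.
\end{equation}
For $a = -\tan(\pi\theta/2)$ and $b = \sin(\pi\theta)$, this matrix is $R_{\theta}$.

Let $G_k$ be the group of all lifts of elements of $G$ under the covering $x \mapsto 2^k x$. The projection $\pi_k : G_k \to G$ is a covering of Lie groups, whose kernel is central and generated by $r_k$. Hence $G_k$ commutes with $r_0,\ldots,r_k$. Moreover, $\pi_k(R_{\theta}) = R_{2^k\theta}$, so that
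$$\pi_k(r_{k+1}) = \sigma \qquad \mbox{and} \qquad \pi_k(r_{k+2}) = R_{1/4}.$$

\vspace{0.1cm}

\noindent{\bf Pasting along frequencies.} Our generators will be infinite compositions with one factor in each $G_k$.

\begin{lem}\label{lem-paste}
{\em There are neighborhoods $\mathcal{U}_k$ of the identity in $G_k$ such that, for every sequence $v_k \in \mathcal{U}_k$, the uniform limits
$$F_k := \lim_{l \to \infty} v_k v_{k+1} \cdots v_l$$
exist and belong to $\Diff^{\omega}_0(S^1)$. They satisfy}
\begin{equation}\label{eq-extract}
F_{k+1} = v_k^{-1} F_k \qquad \mbox{and} \qquad F_k \, r_{k+1} F_k^{-1} = v_k \, r_{k+1} v_k^{-1}.
\end{equation}
\end{lem}

\noindent{\bf Proof.} In the coordinate $e^{2\pi i x}$, the group $G$ acts by M\"obius transformations of the unit disk. On any fixed annulus with compact closure in $\C^*$, those close to the identity of $G$ are holomorphic and uniformly close to the identity. We may therefore choose $\mathcal{U}_k$ so that each $v \in \mathcal{U}_k$ has a lift to $\R$ that extends holomorphically to $|\mathrm{Im}\, z| < 2$, with
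$$|v(z) - z| \leq \varepsilon_k, \qquad |v'(z) - 1| \leq \varepsilon_k, \qquad \mbox{where } \varepsilon_k := 2^{-k-3}.$$
As $\sum \varepsilon_k = 1/4$, each composition $v_k \cdots v_l$ is defined on $|\mathrm{Im}\, z| < 3/2$. There, its derivative differs from $1$ by at most $e^{1/4} - 1 < 1/3$, so it is $2$-Lipschitz. Thus
$$|v_k \cdots v_l v_{l+1}(z) - v_k \cdots v_l(z)| \leq 2\varepsilon_{l+1} \qquad \mbox{for } |\mathrm{Im}\, z| < 1.$$
The limit is holomorphic on this strip, preserves $\R$, commutes with $z \mapsto z+1$, and satisfies $|F_k' - 1| \leq 1/3$. It hence defines an element of $\Diff^{\omega}_0(S^1)$. Finally, $F_k = v_k F_{k+1}$, and $F_{k+1}$ commutes with $r_{k+1}$ because all its factors do. This gives (\ref{eq-extract}). $\hfill\square$

\vspace{0.3cm}

\noindent{\bf Recovering the pieces through the affine relation.} By (\ref{eq-extract}), a group that contains $F_k$ and $r_{k+1}$ also contains $v_k r_{k+1} v_k^{-1}$. To go on, we need $v_k$ itself, as well as $r_{k+2}$. This can be arranged by using several infinite compositions at the same time. Their number must not depend on $k$, which explains the order of the quantifiers below.

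\begin{lem}\label{lem-key}
{\em There is an integer $m$ with the following property. For every neighborhood $\mathcal{U}$ of the identity in $G$, there exist $\delta > 0$ and $L$ such that, whenever $|\theta| < \delta$, one can find $v_1,\ldots,v_m \in \mathcal{U}$ for which each of
$$v_1, \ \ldots, \ v_m, \ R_{1/4}, \ R_{\theta}$$
is a word of length at most $L$ in $v_1 \sigma v_1^{-1}, \ldots, v_m \sigma v_m^{-1}$.}
\end{lem}

\noindent{\bf Proof.} Let $\lambda := 2^{1/4}$ and $A := \Z[\lambda,\lambda^{-1}]$. Let $\Lambda \subset G$ be generated by $\sigma$ and all $U(a)$ with $a \in A$. It is dense in $G$, since $A$ is dense in $\R$. It contains $R_{1/4}$, by (\ref{eq-three}) with $a = 1-\sqrt{2}$ and $b = 1/\sqrt{2}$. It also contains $D := \mathrm{diag}(\lambda,\lambda^{-1})$: take $a = \lambda$ and $b = -1/\lambda$ in (\ref{eq-three}), and multiply on the right by $\sigma$. Since $DU(t)D^{-1} = U(\lambda^2 t)$, the group $\Lambda$ is generated by the four elements $\sigma$, $D$, $U(1)$ and $U(\lambda)$.

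The element $E := D^2 = D\sigma D^{-1}\sigma^{-1}$ satisfies the affine relation $EU(t)E^{-1} = U(2t)$. Therefore,
\begin{equation}\label{eq-affine}
U(t) = E \cdot \big( U(t) E^{-1} U(t)^{-1} \big) \qquad \mbox{for all } t \in \R.
\end{equation}
The normal closure of $\sigma$ in $\Lambda$ contains $E$, so by (\ref{eq-affine}) it is all of $\Lambda$. Being finitely generated, $\Lambda$ is thus generated by finitely many conjugates $h_1\sigma h_1^{-1},\ldots,h_p\sigma h_p^{-1}$, with $h_i \in \Lambda$. We fix these and put $m := 3(p+3)$.

Given $\mathcal{U}$, take a neighborhood $\mathcal{V}$ of the identity with $\mathcal{V}\mathcal{V} \subset \mathcal{U}$. We claim that there are $c_0,\ldots,c_{p+2} \in \Lambda \cap \mathcal{V}$ such that the elements $\sigma_i := c_i\sigma c_i^{-1}$ generate $\Lambda$. (For dense subgroups generated close to the identity, compare \cite{BG}.)

In the hyperbolic plane, $\sigma$ is the half-turn about a point $o$. Let $c_0 := Id$, and choose $c_1,c_2 \in \Lambda \cap \mathcal{V}$ very close to the identity so that $o$, $c_1(o)$, $c_2(o)$ do not lie on a geodesic. Then $B_1 := \sigma_1\sigma^{-1}$ and $B_2 := \sigma_2\sigma^{-1}$ are hyperbolic, with distinct axes crossing at $o$. They hence generate a nonelementary group. If this group were discrete, J{\o}rgensen's inequality \cite{Jo} would give
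$$|\mathrm{tr}^2 B_1 - 4| + |\mathrm{tr}\,[B_1,B_2] - 2| \geq 1,$$
which fails for $c_1,c_2$ close enough to the identity. So $\Delta := \langle \sigma_0,\sigma_1,\sigma_2 \rangle$ is nonelementary and nondiscrete. As every nontrivial proper connected Lie subgroup of $G$ has an elementary normalizer, $\Delta$ is dense. For $1 \leq i \leq p$, we can thus pick $c_{i+2} \in \Delta h_i \cap \mathcal{V}$. The group generated by $\sigma_0,\ldots,\sigma_{p+2}$ contains $\Delta$, hence every $h_i\sigma h_i^{-1}$. This proves the claim.

Let $L'$ bound the lengths of $c_0,\ldots,c_{p+2}$, $E$ and $R_{1/4}$ with respect to the $\sigma_i$. Choose $\delta$ so that, for $|\theta| < \delta$, both $U(a)$ and $U(-b)$ lie in $\mathcal{V}$, where $a = -\tan(\pi\theta/2)$ and $b = \sin(\pi\theta)$. We take for $v_1,\ldots,v_m$ the elements
$$c_i, \qquad U(a)\,c_i, \qquad U(-b)\,c_i \qquad (0 \leq i \leq p+2).$$
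The corresponding conjugates of $\sigma$ are the $\sigma_i$ and the $U(t)\sigma_i U(t)^{-1}$, for $t \in \{a,-b\}$. With respect to them, $U(t)E^{-1}U(t)^{-1}$ has length at most $L'$. By (\ref{eq-affine}), $U(t)$ has length at most $2L'$. So each $v_j$ has length at most $3L'$ and, by (\ref{eq-three}), $R_{\theta}$ has length at most $L := 6L'+2$. $\hfill\square$

\vspace{0.3cm}

\noindent{\bf The distortion estimate.} Apply Lemma \ref{lem-key} to $\pi_k(\mathcal{U}_k)$, and lift the resulting elements to $\mathcal{U}_k$. An identity in $G$ lifts to $G_k$ up to one of the $2^k$ powers of $r_k = r_{k+1}^2$. We thus obtain $\delta_k > 0$ and an integer $M_k$ such that, for every $|\theta_k| < \delta_k$, there are $v_{k,1},\ldots,v_{k,m} \in \mathcal{U}_k$ for which
\begin{equation}\label{eq-list}
v_{k,1}, \ \ldots, \ v_{k,m}, \ r_{k+2}, \ R_{\theta_k}
\end{equation}
are words of length at most $M_k$ in $r_{k+1}$ and the elements $v_{k,i}\, r_{k+1} v_{k,i}^{-1}$.

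Let $(\theta_k)$ be any sequence with $|\theta_k| < \delta_k$. Set $F_{k,i} := v_{k,i}v_{k+1,i}\cdots$ and
$$S := \{ r_1, F_{0,1},\ldots,F_{0,m} \}.$$
Define $N_0 := 1$ and $N_{k+1} := (3M_k+1)N_k$. We check by induction that $r_{k+1}$ and all the $F_{k,i}$ belong to $\langle S \rangle$ and have length at most $N_k$. This is clear for $k=0$. If it holds for $k$, then $v_{k,i}\, r_{k+1} v_{k,i}^{-1}$ has length at most $3N_k$, by (\ref{eq-extract}). So the elements (\ref{eq-list}) have length at most $3M_kN_k$, and $F_{k+1,i} = v_{k,i}^{-1}F_{k,i}$ has length at most $N_{k+1}$. This closes the induction, and also shows that
$$\| R_{\theta_k} \|_S \leq N_{k+1} \qquad \mbox{for all } k.$$
The numbers $N_k$ do not depend on $(\theta_k)$.

Finally, apply Lemma \ref{lem-Lie} to the flow of rotations, and let $V_k := V(\delta_k)$. A sequence $g_k \in V_k$ is described by three sequences of angles. The union of the three corresponding sets $S$ with $\{\gamma_1,\gamma_2,\gamma_3\}$ proves Proposition \ref{prop-main} for $d=1$, with $L_k := 3N_{k+1}+6$.

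\section{Distortion in class $C^{\omega}$ on $S^d$ for $d \geq 3$}

In higher dimension we can choose pieces that commute, so they are easy to separate. The difficulty is now to convert a piece of high frequency into a rigid rotation, using finitely many auxiliary maps that do not depend on the frequency.

Put $m := d-3$, and write the points of $S^d \subset \C \times \C \times \R^m$ as $(z_1,z_2,w)$. We also write $y := (z_2,w) \in \R^{m+2}$. Consider the flows
$$\rho^t(z_1,z_2,w) := (e^{it}z_1,z_2,w), \qquad \eta^t(z_1,z_2,w) := (e^{it}z_1,e^{it}z_2,w).$$
If $\varphi$ is one of them and $u : S^d \to \R$ is real-analytic and $\varphi$-invariant, we define the {\em twist} $\varphi[u] : x \mapsto \varphi^{u(x)}(x)$. Maps of this kind are a classical tool in the analytic category; see \cite{FK,Ts}. We have
\begin{equation}\label{eq-twist}
\varphi[u+u'] = \varphi[u]\,\varphi[u'] \qquad \mbox{and} \qquad h^{-1}\varphi[u]\,h = \varphi[u \circ h]
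\end{equation}
for every diffeomorphism $h$ that commutes with $\varphi$. In particular, $\varphi[u] \in \Diff^{\omega}_0(S^d)$.

The Hopf map $X = (X_1,X_2,X_3)$, given by
$$X_1 + iX_2 := 2z_1\bar{z}_2, \qquad X_3 := |z_1|^2 - |z_2|^2,$$
is $\eta$-invariant. Its norm is $b := |z_1|^2+|z_2|^2$, which equals $1-|w|^2$ on $S^d$. Our pieces will be twists along $\eta$ by multiples of
$$u_q := \mathrm{Re}\,(X_1+iX_2)^q.$$

\vspace{0.1cm}

\noindent{\bf The auxiliary generators.} Let $\Gamma_0 \subset \Diff^{\omega}_0(S^d)$ be generated by the following finitely many maps.

\vspace{0.15cm}

\noindent (a) The unit quaternions $(3+4\mathbf{i})/5$ and $(3+4\mathbf{j})/5$, seen in $\SU(2)$ and acting on $(z_1,z_2)$. They have infinite order and generate a dense subgroup $\Lambda_1 \subset \SU(2)$, which commutes with $\eta$.

\vspace{0.15cm}

\noindent (b) The rotations of angle $\arccos(3/5)$ in the coordinate planes of the variable $y$. They generate a dense subgroup $\Lambda_2 \subset \SO(m+2)$, which commutes with $\rho$.

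\vspace{0.15cm}

\noindent (c) For $\varepsilon = 1/2$ and $\varepsilon = 1/\pi$, the map
$$h_{\varepsilon}(z_1,z_2,w) := \big( z_1\sqrt{1+\varepsilon|z_2|^2}, \ z_2\sqrt{1-\varepsilon|z_1|^2}, \ w \big),$$
which commutes with $\eta$.

\vspace{0.15cm}

\noindent (d) The map $\tilde{h}(z_1,y) := \big( z_1\sqrt{1+|y|^2/2}, \ y\sqrt{1-|z_1|^2/2} \big)$, which commutes with $\rho$.

\vspace{0.15cm}

\noindent (e) If $m \geq 1$, the rotation $\iota(z_1,z_2,w) := (z_1,\bar{z}_2,-w_1,w_2,\ldots,w_m)$.

\vspace{0.15cm}

Let us check that $h_{\varepsilon}$ is a diffeomorphism. It acts on $(\alpha,\beta) := (|z_1|^2,|z_2|^2)$ by
$$(\alpha,\beta) \mapsto (\alpha+\varepsilon\alpha\beta, \ \beta-\varepsilon\alpha\beta).$$
This map has Jacobian $1+\varepsilon(\beta-\alpha) > 0$, and it is a monotone bijection of each segment $\{\alpha+\beta = b, \ \alpha,\beta \geq 0\}$ with $b \leq 1$. So $\alpha$ and $\beta$ are analytic functions of the image point, and dividing by the square roots gives an analytic inverse. Letting $\varepsilon$ decrease to $0$ gives an isotopy to the identity. The same argument applies to $\tilde{h}$.

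The real matrices of $\Lambda_1$ and $\Lambda_2$ have rational entries. This allows us to take exact averages.

\begin{lem}\label{lem-average}
{\em Let $K \subset \SO(d+1)$ be a compact group, and let $\Lambda \subset K$ be a dense subgroup of rational matrices. On polynomials of bounded degree, the averaging operator $u \mapsto \int_K u \circ g \, dg$ is a finite $\Q$-linear combination of the operators $\lambda^* : u \mapsto u \circ \lambda$, with $\lambda \in \Lambda$.}
\end{lem}

\noindent{\bf Proof.} The real span of the $\lambda^*$ is closed, so it contains the averaging operator. This operator is the projection onto the intersection of the kernels of the $\lambda^* - Id$, along the sum of their images. Both subspaces are rational, so its matrix in the basis of monomials is rational. A rational vector in the real span of rational vectors lies in their rational span. $\hfill\square$

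\vspace{0.3cm}

\noindent{\bf From a twist to a rigid rotation.} Let $\zeta := \eta$ if $d=3$, and $\zeta := \rho$ if $d \geq 4$. In what follows, a word may involve elements of $\Gamma_0$ as constants.

\begin{lem}\label{lem-convert}
{\em For every $q \geq 1$, there exist real polynomials $a_1,\ldots,a_4$ in $|w|^2$ and a word $W$ such that}
$$\zeta^t = W\big( \eta[t a_1 u_q],\ldots,\eta[t a_4 u_q] \big) \qquad \mbox{for all } t \in \R.$$
\end{lem}

\noindent{\bf Proof.} Given $a_1,\ldots,a_4$ and $\varphi \in \{\rho,\eta\}$, call a $\varphi$-invariant function $u$ {\em $\varphi$-accessible} if there are an integer $M \geq 1$ and a word $W$ such that
$$\varphi[Mtu] = W\big( \eta[t a_1 u_q],\ldots,\eta[t a_4 u_q] \big) \qquad \mbox{for all } t \in \R.$$
By (\ref{eq-twist}), these functions form a $\Q$-vector space, stable under composition with the elements of $\Gamma_0$ that commute with $\varphi$. It suffices to choose the $a_j$ so that some constant $c \neq 0$ is $\zeta$-accessible, for we can then divide them by $Mc$.

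\vspace{0.2cm}

\noindent{\em Step 1: reaching functions of $|w|^2$.} The group $\SU(2)$ acts on $X$ through $\SO(3)$, and the homogeneous harmonic polynomials of degree $q$ in $X$ form an irreducible representation. This space is therefore spanned by the $\Lambda_1$-orbit of $u_q$. It contains the zonal harmonic
$$Z_q := b^q P_q(\xi), \qquad \xi := X_3/b,$$
where $P_q$ is the Legendre polynomial. All these polynomials have rational coefficients in the real coordinates of $\C^2$, so $Z_q$ is a rational combination of the $u_q \circ \lambda$, $\lambda \in \Lambda_1$. Hence $a_jZ_q$ is $\eta$-accessible, and so is $a_j \cdot (Z_q \circ h_{\varepsilon})$.

The map $h_{\varepsilon}$ preserves $b$ and sends $X_3$ to $X_3+\varepsilon(b^2-X_3^2)/2$. As $Z_q$ is a polynomial in $b$ and $X_3$, so is $Z_q \circ h_{\varepsilon}$. On a nontrivial orbit of $\SU(2)$, the function $\xi$ is uniformly distributed in $[-1,1]$. The average of $Z_q \circ h_{\varepsilon}$ over $\SU(2)$ is thus $b^q p_q(\varepsilon b)$, where
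$$p_q(x) := \frac{1}{2} \int_{-1}^{1} P_q\Big( \xi + \frac{x}{2}(1-\xi^2) \Big) \, d\xi.$$
By Lemma \ref{lem-average}, $a_j b^q p_q(\varepsilon b)$ is $\eta$-accessible.

The polynomial $p_q$ has rational coefficients. It is nonzero, as the coefficient of $x^q$ is a nonzero multiple of $\int_{-1}^1 (1-\xi^2)^q d\xi$. Since $\pi$ is transcendental, the only common complex root of $b^qp_q(b/2)$ and $b^qp_q(b/\pi)$ is $b=0$. Their greatest common divisor is thus $b^N$, for some $N \geq 1$ depending only on $q$. Let $I_j$ denote the ideal $(1-s)^j\,\R[s]$. Recalling that $b = 1-|w|^2$, B\'ezout's identity yields:

\vspace{0.15cm}

\noindent $(*)$ For any prescribed $g \in I_N$, a suitable choice of $a_1,a_2$ (or of $a_3,a_4$) makes $g(|w|^2)$ an $\eta$-accessible function.

\vspace{0.15cm}

If $d=3$, then $|w|^2=0$, and $g = (1-s)^N$ finishes the proof. From now on, $m \geq 1$.

\vspace{0.2cm}

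\noindent{\em Step 2: reaching functions of $|y|^2$.} For $u = g(|w|^2)$ we have
$$\eta[u] \ \iota^{-1}\eta[u]\,\iota = \rho[2u].$$
So the functions in $(*)$ are also $\rho$-accessible. By Lemma \ref{lem-average}, the same holds for their averages over $\SO(m+2)$. On the unit sphere of $\R^{m+2}$, the function $|w|^2$ has density $\frac{m}{2}\tau^{m/2-1}$ on $[0,1]$. The average of $g(|w|^2)$ is therefore $(\mathcal{A}g)(|y|^2)$, where
$$(\mathcal{A}g)(s) := \frac{m}{2} \int_0^1 g(s\tau)\,\tau^{m/2-1} \, d\tau.$$
This operator multiplies $s^j$ by $m/(m+2j)$. It is hence invertible on $\R[s]$, with $\mathcal{A}^{-1}f = f + \frac{2}{m}sf'$. In particular,
\begin{equation}\label{eq-ideal}
\mathcal{A}^{-1}(I_{N+1}) \subset I_N.
\end{equation}
Let $g_0 := (1-s)^N$ and $f_0 := \mathcal{A}g_0$. Although $g_0$ vanishes at $s=1$, we have $f_0(1) > 0$.

\vspace{0.2cm}

\noindent{\em Step 3: reaching a constant.} The map $\tilde{h}$ acts on $s = |y|^2$ by the polynomial $\kappa$ defined by $1-\kappa(s) = (1-s)(1+s/2)$. Writing $\kappa^*f := f \circ \kappa$, we see that $\kappa^* - (3/2)^j$ maps $I_j$ into $I_{j+1}$. Hence
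$$Q := \prod_{j=1}^{N} \big( \kappa^* - (3/2)^j \big)$$
maps $I_1$ into $I_{N+1}$, while it multiplies constants by a nonzero number. Since $f_0(1) \neq 0$, we get
$$Qf_0 = c + f_1, \qquad \mbox{with } c \neq 0 \mbox{ and } f_1 \in I_{N+1}.$$
By (\ref{eq-ideal}), $g_1 := \mathcal{A}^{-1}f_1$ lies in $I_N$. Use $(*)$ to choose $a_1,a_2$ for $g_0$, and $a_3,a_4$ for $g_1$. By Step 2, both $f_0(|y|^2)$ and $f_1(|y|^2)$ are $\rho$-accessible. So is $(Qf_0)(|y|^2)$, because $Q$ is a polynomial in $\kappa^*$ with rational coefficients. Therefore, $c$ is $\rho$-accessible. $\hfill\square$

\vspace{0.3cm}

\noindent{\bf Pasting the twists.} Let $a_{k,1},\ldots,a_{k,4}$ and $W_k$ be given by Lemma \ref{lem-convert} for $q = 2^k$. Choose $\delta_k > 0$ so that the four polynomials $\delta_k a_{k,j}u_{2^k}$, extended to $\C^{d+1}$, are bounded by $1$ on the ball of radius $2$. Apply Lemma \ref{lem-Lie} to $\zeta$, and put $V_k := V(\delta_k)$. In this section we write $r_k := \rho^{\pi/2^k}$, and we fix integers $l_k > k$ such that $r_{l_k} \in V_k$.

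Now let $g_k \in V_k$ be any sequence. By the definition of $V_k$, there are times $t_{k,1},\ldots,t_{k,2\nu} \in (-\delta_k,\delta_k)$ such that both $g_k$ and $r_{l_k}$ are words of length at most $3\nu$ in $\gamma_1,\ldots,\gamma_{\nu}$ and the $\zeta^{t_{k,i}}$. For $1 \leq i \leq 2\nu$ and $1 \leq j \leq 4$, define
$$F_{k,i,j} := \eta\Big[ \sum_{l \geq k} 2^{k-l-1}\, t_{l,i}\, a_{l,j}\, u_{2^l} \Big].$$
The series converges uniformly on a complex neighborhood of $S^d$, so these maps belong to $\Diff^{\omega}_0(S^d)$. Let $S$ consist of the generators of $\Gamma_0$, the elements $\gamma_1,\ldots,\gamma_{\nu}$, the rotation $r_0$, and the $8\nu$ maps $F_{0,i,j}$.

\vspace{0.3cm}

\noindent{\bf The distortion estimate.} The rotation $r_k$ commutes with $\eta$ and multiplies $X_1+iX_2$ by $e^{i\pi/2^k}$. It thus changes the sign of $u_{2^k}$, and it preserves $u_{2^l}$ for $l > k$. By (\ref{eq-twist}),
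$$F_{k,i,j} \ r_k^{-1} F_{k,i,j}\, r_k = F_{k+1,i,j}, \qquad F_{k,i,j} \ r_k^{-1} F_{k,i,j}^{-1}\, r_k = \eta[t_{k,i}\, a_{k,j}\, u_{2^k}].$$
Suppose that $r_k$ and all the $F_{k,i,j}$ lie in $\langle S \rangle$, which is the case for $k=0$. The first identity gives the $F_{k+1,i,j}$. The second one, combined with the word $W_k$, gives the $\zeta^{t_{k,i}}$. From these we obtain $g_k$ and $r_{l_k}$, and finally $r_{k+1}$, which is a power of $r_{l_k}$.

By induction, every $g_k$ lies in $\langle S \rangle$. None of the words used in this process depends on the sequence $(g_k)$. Hence $\|g_k\|_S \leq L_k$ for integers $L_k$ independent of this sequence, and the proof of Proposition \ref{prop-main} is complete.

\begin{rem}\label{rem-S2}
Neither construction applies to $S^2$. The second one needs two commuting circle actions. The first one writes rotations as products of commutators of maps that are isotopic to the identity within the centralizer of a rotation of high order. On $S^2$ such maps fix the poles, and the derivative at a pole is a homomorphism to $\C^*$, which makes this impossible. We do not know whether irrational rotations are distorted in $\Diff^{\omega}_0(S^2)$.
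\end{rem}

\section{Appendix: no general encoding lemma in class $C^{\omega}$}

In class $C^{\infty}$, Proposition \ref{prop-main} holds with the whole identity component of the diffeomorphism group in place of $\SL(d+1,\R)$ \cite{Av,Mi}. We show here that its analytic counterpart fails on the circle, even if no bound on the lengths is required. We use a metric entropy count, of the kind introduced by Vitushkin and Kolmogorov for superpositions of functions (see \cite{KT}).

Fix any sequence $0 < \varepsilon_k \leq 1/6$. For $k,j \geq 1$, let $a_{k,j}$ be independent random variables, with $a_{k,j}$ uniform in $[-e^{-j},e^{-j}]$. Since $2\pi\sum_j je^{-j} < 6$, each
$$f_k(x) := x + \varepsilon_k \sum_{j \geq 1} a_{k,j}\cos(2\pi jx)$$
is the lift of a real-analytic circle diffeomorphism. On a fixed complex strip, $f_k - Id$ is $O(\varepsilon_k)$, so the convergence to the identity can be made as fast as we wish.

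\begin{prop}
{\em Almost surely, the diffeomorphisms defined by the $f_k$ do not all lie in a finitely generated subgroup of $\Diff^{\omega}_0(S^1)$.}
\end{prop}

\noindent{\bf Proof.} For an integer $p \geq 1$, let $\mathcal{C}_p$ be the set of lifts $g$ of circle diffeomorphisms such that the Fourier coefficients of $g - Id$ satisfy $|c_j| \leq p\,e^{-|j|/p}$. Given a finitely generated subgroup of $\Diff^{\omega}_0(S^1)$, the group of all its lifts is generated as a monoid by $p$ elements of $\mathcal{C}_p$, for $p$ large enough.

Fix $p$, let $m := 41p^2$, and fix positive words $W_1,\ldots,W_m$ in $p$ letters. There are countably many such choices. It thus suffices to show that the following event has outer probability zero: there exist $g_1,\ldots,g_p \in \mathcal{C}_p$ such that $f_k = W_k(g_1,\ldots,g_p)$ for all $k \leq m$.

For large $N$, the set $\mathcal{C}_p$ is a union of at most $e^{40pN^2}$ subsets of diameter at most $e^{-2N}$ in the uniform norm. Indeed, the coefficients with $|j| > 3pN$ contribute $O(e^{-3N})$ in total. It is then enough to prescribe each of the remaining $6pN+1$ coefficients up to $e^{-3N}$, and there are $O(e^{6N})$ choices for each.

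The elements of $\mathcal{C}_p$ are uniformly Lipschitz, so each $W_k$ is a Lipschitz function on $(\mathcal{C}_p)^p$ for the uniform norm. Suppose that every $g_i$ is confined to one of the subsets above. Then each $a_{k,j}$ with $k \leq m$ is confined to an interval of length $Ce^{-2N}$, where $C$ is independent of $N$ and $j$. For $j \leq N$, this has probability at most $Ce^{-N}$. By independence, our event has outer probability at most
$$e^{40p^2N^2} \big( Ce^{-N} \big)^{mN} = C^{mN} e^{-p^2N^2},$$
which tends to $0$ as $N \to \infty$. $\hfill\square$

\begin{small}
\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov \& A. B. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. {\em Trans. Moscow Math. Soc.} {\bf 23} (1970), 1--35.

\bibitem{Av} A. Avila. Distortion elements in $\Diff^{\infty}(\R/\Z)$. arXiv:0808.2334.

\bibitem{BS} J. Banecki \& T. Szarek. Distortion in the group of circle homeomorphisms. arXiv:2104.11973.

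\bibitem{BG} E. Breuillard \& T. Gelander. On dense free subgroups of Lie groups. {\em J. Algebra} {\bf 261} (2003), 448--467.

\bibitem{CF} D. Calegari \& M. H. Freedman. Distortion in transformation groups (with an appendix by Y. de Cornulier). {\em Geom. Topol.} {\bf 10} (2006), 267--293.

\bibitem{DE} L. Dinamarca \& M. Escayola. Some examples of distorted interval diffeomorphisms of intermediate regularity. arXiv preprint (2020).

\bibitem{EM} H. Eynard-Bontemps \& E. Militon. Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds. arXiv:2507.13770.

\bibitem{EN} H. Eynard-Bontemps \& A. Navas. How (not) to prove (un)distortion for diffeomorphisms of one-manifolds. arXiv:2607.04001.

\bibitem{FK} B. Fayad \& A. Katok. Analytic uniquely ergodic volume-preserving maps on odd spheres. {\em Comment. Math. Helv.} {\bf 89} (2014), 963--977.

\bibitem{FH} J. Franks \& M. Handel. Distortion elements in group actions on surfaces. {\em Duke Math. J.} {\bf 131} (2006), 441--468. Numbering as in arXiv:math/0404532.

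\bibitem{Gr} M. Gromov. {\em Asymptotic invariants of infinite groups.} London Math. Soc. Lecture Note Ser. {\bf 182}, Cambridge Univ. Press (1993).

\bibitem{He} M. Herman. Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations. {\em Publ. Math. IH\'ES} {\bf 49} (1979), 5--233.

\bibitem{Jo} T. J{\o}rgensen. On discrete groups of M\"obius transformations. {\em Amer. J. Math.} {\bf 98} (1976), 739--749.

\bibitem{KT} A. N. Kolmogorov \& V. M. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. {\em Uspekhi Mat. Nauk} {\bf 14} (1959), no. 2, 3--86.

\bibitem{Mi} E. Militon. \'El\'ements de distorsion du groupe des diff\'eomorphismes isotopes \`a l'identit\'e d'une vari\'et\'e compacte. arXiv:1005.1765.

\bibitem{Na} A. Navas. (Un)distorted diffeomorphisms in different regularities. arXiv:2004.07055.

\bibitem{Ts} T. Tsuboi. On the group of real analytic diffeomorphisms. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 601--651.

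\bibitem{Yo} J.-C. Yoccoz. Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 17} (1984), 333--359.

\end{thebibliography}
\end{small}

\end{document}
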